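\documentclass[reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\numberwithin{equation}{section}
\numberwithin{proposition}{section}
\numberwithin{corollary}{section}

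\begin{document}

\title{On nilpotent quotients of complex hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 22E40, 11F27; Secondary 20F14, 32Q15, 11G30}

\begin{abstract}
We prove that every arithmetic lattice of the simplest type in $\PU(n,1)$, $n\ge2$, has subgroups of finite index with torsion-free nilpotent quotients of arbitrarily large class. These quotients contain free nilpotent groups of any prescribed rank and class. It follows that the congruence kernel contains a non-abelian free pro-$p$ group for every $p$. The proof is an explicit construction of a flat triangular connection whose horizontal sections are iterated integrals of theta forms. Integrals of length one give a second result: the bound in the uniform Mordell--Lang theorem cannot be linear in the rank. This answers a question of Stoll.
\end{abstract}

\maketitle

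\section{Introduction}

\subsection{Quotients of complex hyperbolic lattices}
Which infinite groups are quotients of finite index subgroups of a lattice in $\PU(n,1)$? In the real hyperbolic case, the arithmetic lattices defined by quadratic forms are \emph{large}: a subgroup of finite index maps onto a non-abelian free group \cite{Lub}. Largeness of their complex analogues is a long-standing open problem. The large examples known to us have $n\le3$. They come from fibrations of particular ball quotients over curves, see \cite{Der}.

Let $F$ be a totally real number field and $E$ a totally imaginary quadratic extension of $F$. Let $V$ be a hermitian space over $E$ of dimension $n+1\ge3$, of signature $(n,1)$ at one real place of $F$ and definite at the others. We regard $G=\SU(V)$ as an algebraic group over $\Q$. A lattice in $\PU(n,1)$ is \emph{arithmetic of the simplest type} if it is commensurable with the image of an arithmetic subgroup of some such $G$. All non-uniform arithmetic lattices are of this type. Their abelian quotients were constructed by means of theta series.

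\begin{theorem}[\cite{Kaz,Shi}, {\cite[Ch.~VIII]{BW}}]\label{thm:b1}
Some congruence subgroup of $G(\Q)$ has positive first Betti number.
\end{theorem}

A large group has a subgroup of finite index with torsion-free nilpotent quotients of every class. So there is a weaker form of the largeness problem: does a lattice of the simplest type have, up to finite index, torsion-free nilpotent quotients of arbitrarily large class?

Quotients of class two are governed by cup products. Stover and Toledo \cite{ST}, using the results of \cite{BMM} on these products, constructed such quotients for central extensions of the lattices and deduced that the extensions are residually finite. To our knowledge, class three has been reached only through a fibration over a curve, and for no lattice with $n\ge4$.

\subsection{Lower central series and the main theorem}
For a group $\Gamma$ let $\Gamma=\Gamma_1\supset\Gamma_2\supset\dots$ be its lower central series, and let $\gr\Gamma=\bigoplus_j\Gamma_j/\Gamma_{j+1}$ be the associated Lie ring.

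\begin{definition}
Elements $\gamma_1,\dots,\gamma_d\in\Gamma$ are \emph{$c$-free} if the homomorphism from the free Lie algebra on $d$ generators to $\gr\Gamma\otimes\Q$, sending the generators to the classes of the $\gamma_i$, is injective in degrees at most $c$.
\end{definition}

The Lie ring associated with a free group is free \cite[Ch.~5]{MKS}. Hence $c$-free elements generate a free nilpotent group of rank $d$ and class $c$ in the quotient of $\Gamma/\Gamma_{c+1}$ by its torsion subgroup.

Our main result solves the weaker problem for all lattices of the simplest type, uniform or not.

\begin{theorem}\label{thm:main}
For all $d\ge2$ and $c\ge1$ there is a congruence subgroup of $G(\Q)$ such that each of its subgroups of finite index contains $d$ elements which are $c$-free in that subgroup.

In particular, every arithmetic lattice of the simplest type in $\PU(n,1)$, $n\ge 2$, has a subgroup of finite index with a torsion-free nilpotent quotient of class $c$ which contains a free nilpotent group of rank $d$ and class $c$.
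\end{theorem}

The subgroup depends on $c$, and we do not prove that the lattices are large.

The \emph{congruence kernel} of $G$ is the kernel of the map from the profinite completion of a congruence subgroup to its closure in $G(\A_f)$. Theorem~\ref{thm:b1} implies that it is infinite. Theorem~\ref{thm:main} gives more.

\begin{corollary}\label{cor:csp}
For every prime $p$ the congruence kernel of $G$ contains a free pro-$p$ group of rank two.
\end{corollary}

The one-forms used in the proof also bear on a Diophantine question. Let $N(g,r)$ be the largest number of points of a complex curve of genus $g\ge2$, embedded in its Jacobian, that lie in a subgroup of rank $r$. This number is finite \cite{DGH,Kuh}, and explicit upper bounds, exponential in $r$, are given in \cite{YYZ}. Guided by the Zilber--Pink conjecture, Stoll asked whether $N(g,r)=O(g+r)$ \cite[\S2]{Sto}. The answer is negative.

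\begin{theorem}\label{thm:stoll}
There is $\varepsilon>0$ such that $N(2,r)\ge r^{1+\varepsilon/\log\log r}$ for infinitely many $r$. The points can be taken on the curve $y^5=x(1-x)$.
\end{theorem}

Stoll's companion question, on number fields of bounded degree, is not affected.

\subsection{Iterated integrals and geometric motivation}
Nilpotent quotients of a fundamental group are detected by iterated integrals \cite{Chen}. Benditkis and Novikov \cite{BN} studied iterated integrals in order to count zeros of Melnikov functions. They write down a flat connection whose horizontal sections are iterated integrals. It is block triangular with respect to the length, and its graded pieces are tensor powers of the piece of length one, so its properties can be read from ordinary integrals.

In \cite{BN} the integrals are taken on affine curves, and the freeness of the fundamental group shows that the system is non-degenerate. We use a similar system in the opposite direction: we prove its non-degeneracy directly and draw conclusions about the group. The zero estimates of \cite{BN} are not needed.

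The difficulty is flatness. On a curve all products of holomorphic one-forms vanish, whereas on a ball quotient we have to supply many relations among them. We attach a space of theta forms to every line in a positive definite rational quadratic space $W$. The products attached to two orthogonal lines depend only on the plane they span; this is a version of Riemann's theta relation. Orthogonalizing a basis of $W$ in all possible orders gives exactly the relations required. The resulting flags form an apartment of the Tits building of $W$. Such apartments were used by Charlton, Radchenko and Rudenko \cite{CRR} to describe iterated integrals on algebraic tori.

Section~\ref{sec:triangular} contains a general criterion for $c$-freeness. The connection is constructed in Section~\ref{sec:construction} and studied in Section~\ref{sec:properties}. The last two sections prove Theorems~\ref{thm:main} and~\ref{thm:stoll}.

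\section{Horizontal sections of triangular connections}\label{sec:triangular}

Let $\B$ be the complex ball of dimension $n$, on which $G(\R)$ acts through its factor $\SU(n,1)$. Fix $z_0\in\B$ and an arithmetic subgroup $\Gamma\subset G(\Q)$.

\subsection{Periods}
Let $\cH_0$ be a finite-dimensional space of closed holomorphic $\Gamma$-invariant one-forms on $\B$. Each $\gamma\in\Gamma$ defines a functional
\[
\pi_\gamma\in\cH_0^*,\qquad \pi_\gamma(\alpha)=\int_{z_0}^{\gamma z_0}\alpha .
\]

\begin{lemma}\label{lem:periods}
The set $\{\pi_\gamma:\gamma\in\Gamma\}$ is Zariski dense in $\cH_0^*$.
\end{lemma}

\begin{proof}
This set is an additive subgroup, so it suffices to show that it spans $\cH_0^*$. If all periods of $\alpha\in\cH_0$ vanish, a primitive of $\alpha$ is a holomorphic function on $\Gamma\backslash\B$. This space is either compact or has a normal compactification by finitely many points (Baily--Borel). As $n\ge2$, the primitive extends to the compactification and is constant. Thus $\alpha=0$.
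\end{proof}

\subsection{A criterion for freeness}
Let $M=M_0\oplus\dots\oplus M_k$ be a finite-dimensional graded vector space, and let $\Omega\in\End(M)\otimes\cH_0$ lower the degree by one. For $\ell\in\cH_0^*$ put $\Omega(\ell)=(\mathrm{id}\otimes\ell)\Omega\in\End(M)$. Since $d\Omega=0$, the system
\begin{equation}\label{eq:system}
dZ=Z\,\Omega
\end{equation}
is integrable if and only if $\Omega\wedge\Omega=0$.

\begin{proposition}\label{prop:criterion}
Assume that $\Omega\wedge\Omega=0$. Assume also that there are $\lambda_1,\dots,\lambda_d\in\cH_0^*$ such that, for each $j\le c$, the $d^j$ operators
\begin{equation}\label{eq:words}
\Omega(\lambda_{i_1})\cdots\Omega(\lambda_{i_j}),\qquad 1\le i_1,\dots,i_j\le d,
\end{equation}
are linearly independent. Then $\Gamma$ contains $d$ elements which are $c$-free.
\end{proposition}

\begin{proof}
The solution of \eqref{eq:system} with $Z(z_0)=1$ is the finite sum of iterated integrals
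\[
Z(z)=1+\int_{z_0}^z\Omega+\int_{z_0}^z\Omega\,\Omega+\dots,
\]
in which the term of length $j$ lowers the degree by $j$. Since $\Omega$ is $\Gamma$-invariant, $Z(\gamma z)=\rho(\gamma)Z(z)$, where $\rho(\gamma)=Z(\gamma z_0)$. So $\rho$ is a representation of $\Gamma$.

For $\gamma\in\Gamma_j$ the operator $\rho(\gamma)-1$ lowers the degree by at least $j$. Taking the component which lowers it by exactly $j$ defines a homomorphism of Lie algebras $\gr\Gamma\otimes\Q\to\End(M)$. It sends the class of $\gamma\in\Gamma_1$ to $\Omega(\pi_\gamma)$.

The independence of the operators \eqref{eq:words} is a Zariski open condition on $(\lambda_1,\dots,\lambda_d)$. By Lemma~\ref{lem:periods} we may assume that $\lambda_i=\pi_{\gamma_i}$. A nonzero homogeneous Lie polynomial is nonzero in the free associative algebra. If its degree is at most $c$, it therefore takes a nonzero value on the $\Omega(\pi_{\gamma_i})$, and hence on the classes of the $\gamma_i$.
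\end{proof}

\section{Construction of the connection for iterated integrals}\label{sec:construction}

\subsection{Spaces and representations: notation}
The hermitian form $\langle\,,\rangle$ is linear in the first variable. Fix $\delta\in E^*$ with $\bar\delta=-\delta$. Then
\[
\beta(y,y')=\Tr_{E/\Q}\bigl(\delta\langle y,y'\rangle\bigr)
\]
is a $G$-invariant symplectic form on the $\Q$-space $V$. Write $V=X\oplus X'$ with Lagrangian $\Q$-subspaces $X$ and $X'$. The symbol $\cS(\cdot)$ denotes a Schwartz--Bruhat space. Over the finite ad\`eles $\A_f$ it consists of the locally constant functions with compact support.

Let $\psi$ be the character of $\A/\Q$ whose real component is $t\mapsto e^{2\pi it}$. For $a\in\Q_{>0}$ the character $t\mapsto\psi(at)$ defines the Weil representation of the metaplectic group on $\cS(X\otimes\A)$. The metaplectic cover splits over $G(\A)$, compatibly with its canonical splitting over the rational points \cite[\S3.1]{GR}. (The splitting constructed there takes values in the extension by a circle. The local groups $\SU(V_v)$ are perfect, so on $G(\A)$ it takes values in the double cover.) We obtain a representation $\omega_a$ of $G(\A)$ which is smooth at the finite places. By \cite{Weil}, the functional
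\begin{equation}\label{eq:theta}
\Theta(\varphi)=\sum_{x\in X}\varphi(x)
\end{equation}
is invariant under $\omega_a(G(\Q))$.

Let $\cH$ be the space of closed holomorphic one-forms on $\B$ which are invariant under some congruence subgroup. The group $G(\Q)$ acts on $\cH$ by $\gamma\alpha=(\gamma^{-1})^*\alpha$. By strong approximation \cite[\S7.4]{PR}, this extends to a smooth action of $G(\A_f)$.

\subsection{Theta forms}
The next statement is essentially contained in \cite{Kaz,Shi,BW}. We include a proof because we need $\tau$ and $\eta$ to be independent of $a$. For a symmetric bilinear form $\tau$ we write $\tau[x]=\tau(x,x)$.

\begin{proposition}\label{prop:theta}
There are a smooth family $\tau=\tau(z)$, $z\in\B$, of complex symmetric bilinear forms on $X$ with positive definite imaginary part, and a linear map $x\mapsto\eta_x$ from $X$ to the one-forms on $\B$, with the following property. For every $a\in\Q_{>0}$ the formula
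\begin{equation}\label{eq:alpha}
\alpha_a(\varphi)=\sum_{x\in X}\varphi(x)\,e^{\pi ia\tau[x]}\,\eta_x
\end{equation}
defines a nonzero $G(\A_f)$-equivariant map $\alpha_a:\bigl(\cS(X\otimes\A_f),\omega_a\bigr)\to\cH$.
\end{proposition}

\begin{proof}
View $z_0$ as a negative line in the indefinite summand of $V\otimes\R$. Its stabilizer is the connected group
\[
K_\infty=\mathrm S(\U(n)\times\U(1))\times\SU(n+1)^{[F:\Q]-1}.
\]
Let $J$ be the complex structure on $V\otimes\R$ which equals $\pm i$ on $z_0$, on $z_0^\perp$ and on each definite summand, the signs being chosen so that $\beta(y,Jy)>0$. The signs on $z_0$ and $z_0^\perp$ are opposite.

We use the Fock model \cite[Ch.~4]{Fol} of the real component of $\omega_1$. It identifies the span of the Hermite functions in $\cS(X\otimes\R)$ with the polynomials on $(V\otimes\R,J)$. Linear polynomials correspond to linear functions times a Gaussian. Choose $J$-linear coordinates $y_0$ on $z_0$ and $y_1,\dots,y_n$ on $z_0^\perp$. The complexified tangent space of $\B$ at $z_0$ splits as $\fp^+\oplus\fp^-$. Here $\fp^+$ has a basis $\xi_1,\dots,\xi_n$ acting by multiplication by $y_0y_1,\dots,y_0y_n$, and $\fp^-$ acts through the operators $\partial^2/\partial y_0\partial y_j$. Of the two invariant complex structures on $\B$ we use the one for which $\fp^+$ has type $(1,0)$.

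The group $K_\infty$ acts on polynomials by substitution, twisted by a square root of its determinant on the $J$-linear forms. Let $\chi$ be the character by which $y_0$ transforms under substitution. The determinant on the span of $y_1,\dots,y_n$ also equals $\chi$, because the group is special unitary and the signs of $J$ are opposite. The definite summands contribute $1$. So the total determinant is $\chi^2$, and the twist is $\chi$. Therefore the linear map
\[
\Psi(\xi_j)=y_j,\qquad \Psi(\fp^-)=0,
\]
is $K_\infty$-equivariant. It satisfies $\xi\Psi(\xi')=\xi'\Psi(\xi)$ for all $\xi,\xi'\in\fp^+\oplus\fp^-$. Indeed, $y_0y_iy_j$ is symmetric in $i,j$, and $\fp^-$ kills linear polynomials.

It follows that for each $x\in X\otimes\R$ the rule
\[
g_*\xi\longmapsto\bigl(\omega_1(g)\Psi(\xi)\bigr)(x),\qquad g\in G(\R),
\]
defines a closed form of type $(1,0)$ on $\B$. Such a form is holomorphic. The metaplectic group preserves the class of linear functions times complex Gaussians, and it moves the Gaussian by its usual action on the Siegel space. Hence this form equals $e^{\pi i\tau[x]}\eta_x$, with $\tau$ as in the statement and $\eta_x$ linear in $x$. The map $\eta$ is nonzero because $\Psi$ is.

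The real component of $\omega_a$ is obtained from that of $\omega_1$ by the substitution $x\mapsto\sqrt a\,x$. Let $\Psi_a$ be the result of this substitution in $\Psi$. Then the terms of \eqref{eq:alpha} are closed holomorphic forms, the series converges locally uniformly, and
\[
\alpha_a(\varphi)(g_*\xi)=a^{-1/2}\,\Theta\bigl(\omega_a(g)\Psi_a(\xi)\otimes\varphi\bigr).
\]
The invariance of \eqref{eq:theta} gives $\gamma^*\alpha_a(\varphi)=\alpha_a(\omega_a(\gamma)^{-1}\varphi)$ for $\gamma\in G(\Q)$. Since $\varphi$ is fixed by an open subgroup of $G(\A_f)$, we get $\alpha_a(\varphi)\in\cH$, and $\alpha_a$ is equivariant.

Finally, choose $x\in X$ with $\eta_x\ne0$ and a lattice $L\subset X$. Let $\varphi_m$ be the characteristic function of the closure of $x+m!\,L$. By dominated convergence, $\alpha_a(\varphi_m)$ tends to $e^{\pi ia\tau[x]}\eta_x\neq0$ as $m\to\infty$. So $\alpha_a\ne0$.
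\end{proof}

We denote the image of $\alpha_a$ by $\cH_a$.

\subsection{Construction of the system}\label{ssec:system}
Let $W$ be a positive definite quadratic space over $\Q$ with a basis $w_1,\dots,w_k$. For $I\subset\{1,\dots,k\}$ let $W_I$ be the span of the $w_i$ with $i\in I$, and let $D_I$ be their Gram determinant, with $D_\emptyset=1$. Put
\[
\cS_I=\cS(X\otimes W_I\otimes\A_f),\qquad \cS=\bigoplus_I\cS_I .
\]
Thus $\cS_\emptyset=\C$. We give $\cS_I$ the degree $|I|$.

\begin{definition}
An \emph{edge} is a pair $e=(I,I')$ with $I'=I\cup\{i\}$ and $i\notin I$. Let $u_e$ be the component of $w_i$ orthogonal to $W_I$, and put
\begin{equation}\label{eq:ae}
a_e=(u_e,u_e)=D_{I'}/D_I .
\end{equation}
\end{definition}

The decomposition $W_{I'}=W_I\oplus\Q u_e$ identifies $\cS_{I'}$ with $\cS_I\otimes\cS(X\otimes\A_f)$. Define
\[
\Omega_e=\mathrm{id}\otimes\alpha_{a_e}:\ \cS_{I'}\to\cS_I\otimes\cH_{a_e},
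\]
and extend $\Omega_e$ by zero to the other summands of $\cS$. Explicitly, for $\Phi\in\cS_{I'}$ and $y\in X\otimes W_I\otimes\A_f$,
\begin{equation}\label{eq:Omega}
(\Omega_e\Phi)(y)=\sum_{x\in X}\Phi(y+x\otimes u_e)\,e^{\pi ia_e\tau[x]}\,\eta_x .
\end{equation}
The matrix of our connection is
\[
\Omega=\sum_e\Omega_e:\ \cS\to\cS\otimes\cH .
\]
It lowers the degree by one. As before, we write $\Omega(\ell)=(\mathrm{id}\otimes\ell)\Omega$ for $\ell\in\cH^*$.

\section{Properties of the system}\label{sec:properties}

\subsection{Flatness}

\begin{proposition}\label{prop:flat}
$\Omega\wedge\Omega=0$.
\end{proposition}

\begin{proof}
Let $I''=I\cup\{i,j\}$, where $i\ne j$ do not belong to $I$. Two chains of edges lead from $I$ to $I''$: the chain $e,e'$ through $I\cup\{i\}$, and the chain $f,f'$ through $I\cup\{j\}$. We must show that their contributions cancel.

For $\Phi\in\cS_{I''}$, formula \eqref{eq:Omega} gives
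\begin{equation}\label{eq:two}
\begin{split}
(\Omega_e\wedge\Omega_{e'}\,\Phi)(y)=\sum_{x,x'\in X}&\Phi(y+x\otimes u_e+x'\otimes u_{e'})\\
&\times e^{\pi i(a_e\tau[x]+a_{e'}\tau[x'])}\,\eta_x\wedge\eta_{x'},
\end{split}
\end{equation}
and the series converges absolutely. Let $P$ be the orthogonal complement of $W_I$ in $W_{I''}$. Both $(u_e,u_{e'})$ and $(u_f,u_{f'})$ are orthogonal bases of $P$. So the sum \eqref{eq:two} and its analogue for $f,f'$ are both indexed by $X\otimes P$. We compare the terms indexed by the same element
\[
t=x\otimes u_e+x'\otimes u_{e'}=\tilde x\otimes u_f+\tilde x'\otimes u_{f'} .
\]
The values of $\Phi$ agree. The exponents agree too, since both are computed by evaluating at $t$ the tensor product of $\tau$ with the form of $P$.

Let $\bar w_i,\bar w_j$ be the orthogonal projections of $w_i,w_j$ to $P$. Then
\[
u_e\wedge u_{e'}=\bar w_i\wedge\bar w_j=-u_f\wedge u_{f'} .
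\]
Hence $(\tilde x,\tilde x')$ is obtained from $(x,x')$ by a linear substitution of determinant $-1$. As $\eta$ is linear, $\eta_{\tilde x}\wedge\eta_{\tilde x'}=-\eta_x\wedge\eta_{x'}$. The two terms cancel.
\end{proof}

\subsection{Independence of the blocks}
We separate the spaces $\cH_a$ by the characters of a root subgroup which occur in them. This device comes from Howe's theory of rank \cite{Howe}. Let $v$ be a finite place of $F$ which is inert in $E$, let $p$ be its residue characteristic, and let $\mathrm N:E_v\to F_v$ be the norm.

\begin{lemma}\label{lem:separate}
Let $a,a'\in\Q_{>0}$ with $a'/a\notin\mathrm N(E_v^*)$, and let $0\ne\alpha\in\cH_a$. There is an operator $T$ on $\cH$, preserving every $G(\A_f)$-stable subspace, such that $T\alpha\ne0$ and $T\cH_{a'}=0$.
\end{lemma}

\begin{proof}
As $\dim V\ge3$, the space $V_v$ contains an isotropic vector $b\ne0$. The transvections
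\[
u(t):\ y\mapsto y+t\delta\langle y,b\rangle b,\qquad t\in F_v,
\]
form an unbounded subgroup of $\SU(V_v)$. Choose a Lagrangian $\Q_p$-subspace $Y\subset V\otimes\Q_p$ containing $E_vb$. The $u(t)$ lie in the unipotent radical of the stabilizer of $Y$. The double cover has only one splitting over the divisible group $u(F_v)$.

So we may compute $\omega_a(u(t))$ in the Schr\"odinger model attached to $Y$. There it is multiplication by $\psi_p(\pm\frac a2\beta(y,u(t)y))$, where $y\in(V\otimes\Q_p)/Y$ and the sign depends only on conventions. This equals
\[
\psi_p\bigl(\Tr_{F_v/\Q_p}(t\,\nu_a(y))\bigr),\qquad \nu_a(y)=\pm a\,\mathrm N(\delta\langle y,b\rangle).
\]

For a compact open set $O\subset F_v$ choose $h_O\in\cS(F_v)$ whose Fourier transform is the characteristic function of $O$. The operator $T_O=\int h_O(t)u(t)\,dt$ is defined on every smooth representation. It preserves subrepresentations and commutes with equivariant maps. On $\omega_a$ it is multiplication by the characteristic function of $\nu_a^{-1}(O)$. In particular, if $O\subset\pm a\,\mathrm N(E_v^*)$, then $T_O$ kills $\omega_{a'}$ and hence $\cH_{a'}$. We claim that $T_O\alpha\ne0$ for some $O$ of this kind.

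Suppose not, and write $\alpha=\alpha_a(\varphi)$. Let $O_0$ be any compact open subgroup of $F_v$. The function $\nu_a$ is bounded on the support of $\varphi$, and $\mathrm N(E_v^*)$ is open and closed in $F_v^*$. Thus $\varphi=T_{O_0}\varphi+T_O\varphi$ for some compact open $O\subset\pm a\,\mathrm N(E_v^*)$. It follows that $\alpha=T_{O_0}\alpha$. Now $T_{O_0}$ is the average over the annihilator of $O_0$, and these annihilators exhaust $F_v$. So $\alpha$ is fixed by $u(F_v)$.

The stabilizer of $\alpha$ in $\SU(V_v)$ is then open and unbounded. By a theorem of Tits \cite{Pra} it is the whole group. Therefore $\alpha$ is fixed by $G(\Q)\cap(\SU(V_v)\cdot K)$ for some open subgroup $K\subset G(\A_f)$. By strong approximation this group is dense in $G(\R)$. But $\B$ has no nonzero invariant one-form, which is a contradiction.
\end{proof}

\begin{proposition}\label{prop:independent}
For every $k$ the quadratic form on $W$ can be chosen so that the sum of the spaces $\cH_{a_e}$, taken over all edges $e$, is direct.
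\end{proposition}

\begin{proof}
Infinitely many places of $F$ are inert in $E$. So we can choose distinct primes $p_I>4^{k+1}$, one for each nonempty $I$, such that $p_I$ is unramified in $F$ and lies below an inert place $v_I$. A rational number of odd valuation at $p_I$ is not a norm at $v_I$.

For a positive integer $s$ take the Gram matrix with entries
\[
(w_i,w_i)=1+s\,4^i,\qquad (w_i,w_j)=s\,2^{i+j}\quad(i\ne j).
\]
It is the identity plus a positive semidefinite matrix of rank one. Hence
\[
D_I=1+s\sigma_I,\qquad \sigma_I=\sum_{i\in I}4^i .
\]
The $\sigma_I$ are distinct non-negative integers smaller than $4^{k+1}$. By the Chinese remainder theorem, choose $s$ so that $D_I\equiv p_I\pmod{p_I^2}$ for every nonempty $I$. If $I'\ne I$, then
\[
\sigma_ID_{I'}\equiv\sigma_I-\sigma_{I'}\not\equiv0\pmod{p_I}.
\]
So $p_I$ divides $D_I$ exactly once and divides no other $D_{I'}$.

If $e\ne f$ are edges, some nonempty set $I$ is an end of exactly one of them. By \eqref{eq:ae}, the ratio $a_f/a_e$ has valuation $\pm1$ at $p_I$. So it is not a norm at $v_I$.

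Suppose now that $0\ne\alpha\in\cH_{a_e}$ lies in a sum of spaces $\cH_{a_f}$ with $f\ne e$. Lemma~\ref{lem:separate} produces a nonzero element of $\cH_{a_e}$ lying in a sum with one term fewer. Repeating this, we reach the empty sum, which is absurd.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Choose a word $\kappa(1)\kappa(2)\dots\kappa(k)$ in the letters $1,\dots,d$ which contains every word of length $c$ as a block of consecutive letters. Take $W$ of dimension $k$ as in Proposition~\ref{prop:independent}. Consider the edges
\[
e_m=(\{1,\dots,m-1\},\{1,\dots,m\}),\qquad m=1,\dots,k .
\]
By Proposition~\ref{prop:theta} there are $\varphi_m$ with $\alpha_{a_{e_m}}(\varphi_m)\ne0$. By Proposition~\ref{prop:independent} there are $\ell_m\in\cH^*$ such that
\[
\ell_m\bigl(\alpha_{a_{e_m}}(\varphi_m)\bigr)=1,\qquad \ell_m(\cH_{a_e})=0\quad\text{for }e\ne e_m .
\]
Put $\Phi_0=1\in\cS_\emptyset$, and define nonzero elements $\Phi_m\in\cS_{\{1,\dots,m\}}$ by
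\[
\Phi_m(x_1\otimes u_{e_1}+\dots+x_m\otimes u_{e_m})=\varphi_1(x_1)\cdots\varphi_m(x_m).
\]
The functional $\ell_m$ kills every block of $\Omega$ except $\Omega_{e_m}$. Hence
\begin{equation}\label{eq:shift}
\Omega(\ell_m)\Phi_m=\Phi_{m-1},\qquad \Omega(\ell_m)\Phi_{m'}=0\quad\text{for }m'\ne m .
\end{equation}

Let $M\subset\cS$ be the smallest subspace which contains $\Phi_k$ and is stable under all $\Omega(\ell)$, $\ell\in\cH^*$. It is graded, and by \eqref{eq:shift} it contains all $\Phi_m$. For each $\Phi\in\cS$ the tensor $\Omega\Phi$ is a finite sum of products, so the vectors $\Omega(\ell)\Phi$ span a finite-dimensional space. Since $\Omega$ lowers the degree, $M$ is finite-dimensional.

Consequently $\Omega$ restricts to an element of $\End(M)\otimes\cH_0$, for some finite-dimensional $\cH_0\subset\cH$. Some congruence subgroup fixes all forms in $\cH_0$. Let $\Gamma$ be any subgroup of finite index in it.

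Put $\lambda_i=\sum_{m:\,\kappa(m)=i}\ell_m$. By \eqref{eq:shift}, for $j\le m\le k$,
\[
\Omega(\lambda_{i_1})\cdots\Omega(\lambda_{i_j})\,\Phi_m=
\begin{cases}
\Phi_{m-j}&\text{if }\kappa(m-j+1)\dots\kappa(m)=i_1\dots i_j,\\
0&\text{otherwise}.
\end{cases}
\]
Every word of length $j\le c$ occurs in $\kappa$, so the operators \eqref{eq:words} are linearly independent on $M$. The system is flat by Proposition~\ref{prop:flat}. Proposition~\ref{prop:criterion} now gives $d$ elements of $\Gamma$ which are $c$-free.

For the second assertion of the theorem, take $\Gamma$ torsion-free and so small that its image in $\PU(n,1)$ lies in the given lattice. \qed

\begin{proof}[Proof of Corollary~\ref{cor:csp}]
Let $\mathcal C$ be the congruence kernel and $\mathcal P$ a Sylow pro-$p$ subgroup of it. Fix $c$, and take a congruence subgroup $\Gamma$ given by Theorem~\ref{thm:main} for $d=2$. Let $Q$ be the pro-$p$ completion of the quotient of $\Gamma/\Gamma_{c+1}$ by its torsion. The profinite completion of $\Gamma$ contains $\mathcal C$ and maps onto $Q$.

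The quotient of $Q$ by the image of $\mathcal C$ is a finitely generated nilpotent pro-$p$ group. It is also a quotient of a compact open subgroup of $G(\A_f)$. Such a subgroup has no nonzero continuous homomorphism to $\Z_p$, because $G$ is semisimple. So this quotient is finite. Thus $\mathcal C$, and with it $\mathcal P$, has open image in $Q$.

Define $c$-free pairs in $Q$ using $\gr\Gamma\otimes\Q_p$. This is a Zariski open condition on the image of the pair in $H_1(\Gamma,\Q_p)^2$, and some pair satisfies it. So $c$-free pairs form a dense open subset of $Q^2$. The map $\mathcal P^2\to Q^2$ is open, hence their preimage is dense and open in $\mathcal P^2$.

By Baire's theorem, one pair in $\mathcal P^2$ lies in these preimages for all $c$. It defines a homomorphism from the free pro-$p$ group of rank two to $\mathcal P$. The kernel lies in every term of the closed lower central series, so it is trivial.
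\end{proof}

\section{Proof of Theorem~\ref{thm:stoll}}

Linear relations among Hecke translates of a point have been studied for modular curves, see \cite{BP}. We use a modular surface instead, where the theta forms span unusually small representations.

Take $E=\Q(\zeta)$ with $\zeta=e^{2\pi i/5}$, and $n=2$. For a compact open subgroup $K\subset\U(V)(\A_f)$ put
\[
S_K=\U(V)(F)\backslash\bigl(\B\times\U(V)(\A_f)/K\bigr).
\]
These spaces are compact. We need two published results.
\begin{enumerate}
\item[(a)] Hirzebruch's surface \cite{Hir} is the minimal smooth model of the Kummer cover of exponent $5$ of the plane, branched along the six lines of the complete quadrilateral. For a suitable $V$ it is the quotient of $\B$ by a congruence subgroup of $\U(V)(F)$ \cite{YY}.
\item[(b)] The representation $\varinjlim_K H^1(S_K,\C)$ of $\U(V)(\A_f)$ is a direct sum of irreducible admissible representations. At a place $v$ split in $E$, the local component of each summand is induced from a character of a parabolic subgroup of $\GL_3(F_v)$ with Levi factor $\GL_2\times\GL_1$. See \cite{Rog,GR}, and also \cite{Liu}.
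\end{enumerate}

Let $C$ be the genus two curve $y^5=x(1-x)$, and let $\mathcal J$ be its Jacobian. Three concurrent lines of the quadrilateral have equations satisfying $l_1+l_2=l_3$. For $x=l_1/l_3$, the function $x(1-x)$ is a fifth power on the Kummer cover. By (a), there are a neat $K=\prod K_v$ and a nonconstant morphism
\[
f:Y=\Gamma\backslash\B\to C,\qquad \Gamma=\U(V)(F)\cap K .
\]
For $g\in G(\Q)$ let $f_g=f\circ g^{-1}:\B\to C$. Positive constants $c_1,c_2,\dots$ below depend only on $f$ and $K$.

Consider the split places at which $K_v=\GL_3(\cO_v)$. Let $\Sigma$ consist of the first $t$ of them, in the order of increasing norm $q_v$. Let $\varpi_v$ be a uniformizer, and put
\[
n_v=\#\mathbb P^2(\cO_v/\varpi_v^3)=q_v^4(q_v^2+q_v+1),\qquad R=\prod_{v\in\Sigma}n_v .
\]
There are $n_v$ sublattices of $\cO_v^3$ with quotient $\cO_v/\varpi_v^3$, and $n_v$ with quotient $(\cO_v/\varpi_v^3)^2$. Multiply them by $\varpi_v^{-1}$ and $\varpi_v^{-2}$ respectively. We get $2n_v$ distinct lattices in the $\SL_3(F_v)$-orbit of $\cO_v^3$. Each is stable under the principal congruence subgroup $K_v'$ of level $\varpi_v^3$.

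Choose one of these lattices at each $v\in\Sigma$. By strong approximation, some $g\in G(\Q)$ carries $\cO_v^3$ to the chosen lattice for $v\in\Sigma$ and lies in $K_v$ for $v\notin\Sigma$. Taking one $g$ for each choice, we obtain a set $\mathcal G$ of $2^tR$ elements in distinct cosets $g\Gamma$.

Let $K'$ be obtained from $K$ by replacing $K_v$ with $K_v'$ for $v\in\Sigma$, and let $Y'=(\U(V)(F)\cap K')\backslash\B$. For $g\in\mathcal G$ we have $K'\subset gKg^{-1}$. So $f_g$ descends to $Y'$, and it is the composition of a finite \'etale map $Y'\to Y$ with $f$.

\begin{lemma}\label{lem:many}
At least $c_12^tR$ of the maps $f_g$, $g\in\mathcal G$, are distinct.
\end{lemma}

\begin{proof}
The automorphisms of $\B$ in $\PU(2,1)$ which preserve $f:\B\to C$ form a closed subgroup containing the lattice $\Gamma$. By Borel's density theorem its Lie algebra is an ideal. Since $f$ is nonconstant, the subgroup is discrete, so $\Gamma$ has finite index in it. The center of $G(\Q)$ is finite. Hence the number of cosets $g\Gamma$ giving any one map is bounded independently of $t$.
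\end{proof}

\begin{lemma}\label{lem:rank}
For every $z\in Y'$, the differences of the points $f_g(z)$, $g\in\mathcal G$, generate a subgroup of $\mathcal J(\C)$ of rank at most $c_2R$.
\end{lemma}

\begin{proof}
The surface $Y$ is a component of $S_K$. Extend the classes in $f^*H^1(C,\C)$ by zero to the other components. They lie in a finite sum $\Pi$ of irreducible representations as in (b), each having a nonzero $K$-fixed vector. This sum does not depend on $t$.

A representation induced as in (b) is a space of sections of a line bundle over $\mathbb P^2(F_v)$, and $K_v'$ has $n_v$ orbits on this plane. So the $K_v'$-fixed subspace has dimension at most $n_v$. Therefore
\[
\dim\Pi^{K'}\le R\,\dim\Pi^K .
\]
All spaces $f_g^*H^1(C,\C)$, $g\in\mathcal G$, lie in the restriction of $\Pi^{K'}$ to $Y'$. Hence the maps $f_g^*$ span a complex space of dimension at most $4R\dim\Pi^K$. They are defined over $\Z$, so they generate a group of at most this rank.

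It remains to pass from cohomology to points. Fix an embedding $C\subset\mathcal J$. For a morphism $h:Y'\to\mathcal J$, push forward by $h$ the self-intersection of the canonical class. This is a zero-cycle of positive degree, defined up to rational equivalence. Add up its points and divide by its degree, and call the result $\mu(h)\in\mathcal J(\C)\otimes\Q$.

The map $\mu$ is additive, and it sends a constant morphism to its value. The canonical class pulls back under \'etale maps, so $\mu(f_g)$ equals the same invariant of $f$ on $Y$. In particular it does not depend on $g$.

Suppose that $\sum m_gf_g^*=0$ with $m_g\in\Z$ and $\sum m_g=0$. Then the morphism $\sum m_gf_g:Y'\to\mathcal J$ is constant, and its invariant $\mu$ vanishes. So its value is a torsion point. Thus every relation among the differences of the $f_g^*$ holds, up to torsion, among the differences of the points $f_g(z)$.
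\end{proof}

Choose $z\in Y'$ at which distinct maps $f_g$ take distinct values, and embed $C$ in $\mathcal J$ using one of these values as the base point. Put $r=\lceil c_2R\rceil$. Lemmas~\ref{lem:many} and~\ref{lem:rank} give
\[
N(2,r)\ge c_3\,2^t\,r .
\]
Split places have positive density, so $q_v\le c_4t\log t$ for $v\in\Sigma$ and $t\ge2$. For large $t$ it follows that $t\le\log r\le c_5t\log t$, and hence $t\ge c_6\log r/\log\log r$. Letting $t\to\infty$ proves Theorem~\ref{thm:stoll}. \qed

\end{document}
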